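\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\id}{{\rm id}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Fundamental groups of Ricci-flat and Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} \noindent
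We show that the fundamental groups of closed Ricci-flat manifolds are precisely
the finitely generated virtually abelian groups. The main point is that every finite
group is the fundamental group of a smooth projective variety with trivial canonical
bundle. We also determine the fundamental groups of compact K\"ahler manifolds with
vanishing first Chern class, and of almost Ricci-flat manifolds. Finally, every finite
$p$-group whose elements of order $p$ commute is realised with full holonomy $\SU(n)$.
\end{abstract}

\section{Introduction}
Ricci curvature restricts the topology of a closed manifold most visibly through its
fundamental group. A group is \emph{virtually abelian} if it has an abelian subgroup of
finite index. The basic restriction was found by Cheeger and Gromoll \cite{CG}:

\begin{theorem*}
The fundamental group of a closed Riemannian manifold with nonnegative Ricci curvature
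is virtually abelian.
\end{theorem*}

Wilking \cite{Wilking} proved the converse: every finitely generated virtually abelian
group occurs. For a finite group this is easy, since the group embeds in some $\SU(N)$ and
then acts freely on it by translations. No such source of free actions is available if the
Ricci curvature is required to vanish. By Bochner's theorem, a simply connected closed
Ricci-flat manifold has only finitely many isometries. This leaves the following problem,
whose answer was, to our knowledge, unknown even for finite groups:
\emph{Which groups are fundamental groups of closed Ricci-flat manifolds, and which ones
occur for Ricci-flat K\"ahler manifolds?} We answer both parts.

\subsection{Ricci-flat and almost Ricci-flat manifolds}
All manifolds are connected, and all varieties are complex. Serre \cite{Serre} showed that
any finite group is the fundamental group of a smooth projective variety. Our starting
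point is that the variety can be taken to have trivial canonical bundle.

\begin{theorem} \label{thm:finite}
Every finite group is the fundamental group of a smooth projective variety with trivial
canonical bundle.
\end{theorem}

By Yau's theorem \cite{Yau} such a variety has a Ricci-flat K\"ahler metric. Twisted
products with flat tori then give all the groups allowed by Cheeger and Gromoll.

\begin{theorem} \label{thm:ricciflat}
A group is the fundamental group of a closed Ricci-flat Riemannian manifold if and only if
it is finitely generated and virtually abelian. Each such group occurs in all sufficiently
large dimensions.
\end{theorem}

A closed manifold is called \emph{almost Ricci-flat} if, for every $\epsilon>0$, it has a
Riemannian metric of diameter at most one with $|\Ric| \leq \epsilon$.

\begin{theorem} \label{thm:almost}
A group is the fundamental group of an almost Ricci-flat manifold if and only if it is
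finitely generated and virtually nilpotent. For each such group the metrics may be chosen
with sectional curvature bounded independently of $\epsilon$.
\end{theorem}

\subsubsection{The K\"ahler case}
A finitely generated virtually abelian group $\Gamma$ fits into an exact sequence
\begin{equation} \label{eq:ext}
0 \longrightarrow \bbZ^d \longrightarrow \Gamma \longrightarrow G \longrightarrow 1
\end{equation}
with $G$ finite. Conjugation gives a representation $\mu: G \to \GL(d,\bbZ)$. Baues and
Riesterer \cite[Theorem 1.1]{BR} proved that $\Gamma$ is a K\"ahler group, that is, the
fundamental group of a compact K\"ahler manifold, exactly when $\mu(G)$ commutes with a
complex structure on $\bbR^d$. We show that the triviality of the canonical bundle imposes
no further condition.

\begin{theorem} \label{thm:kaehler}
For a group $\Gamma$ the following are equivalent:
\begin{enumerate}
\item $\Gamma$ is the fundamental group of a smooth projective variety with trivial
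canonical bundle.
\item $\Gamma$ is the fundamental group of a compact Ricci-flat K\"ahler manifold.
\item $\Gamma$ is the fundamental group of a compact K\"ahler manifold with nef
anticanonical bundle.
\item $\Gamma$ is a virtually abelian K\"ahler group.
\item $\Gamma$ is an extension \eqref{eq:ext} in which $\mu(G)$ commutes with a complex
structure on $\bbR^d$.
\end{enumerate}
\end{theorem}

According to the recent preprint \cite{OAI}, every compact K\"ahler manifold of Kodaira
dimension zero has virtually abelian fundamental group. Granting that result, the groups of
Theorem \ref{thm:kaehler} are also exactly the fundamental groups of compact K\"ahler
manifolds of Kodaira dimension zero. We do not use \cite{OAI} anywhere else.

\subsection{Calabi--Yau manifolds with full holonomy}
The universal covering of the variety in Theorem \ref{thm:finite} is a product of
Calabi--Yau manifolds. For a large class of $p$-groups a single factor suffices.

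\begin{theorem} \label{thm:pgroups}
Let $P$ be a non-trivial finite $p$-group in which any two elements of order $p$ commute.
Let $k$ be a positive multiple of $4$, and put $m = k|P|/p$. Then $P$ acts freely on a
smooth complete intersection of $m$ hypersurfaces of degree $p$ in $\bbP^{pm-1}$. The
quotient is a projective manifold of dimension $n=(p-1)m-1$ with fundamental group $P$,
and it has a Ricci-flat K\"ahler metric with holonomy $\SU(n)$.
\end{theorem}

The hypothesis holds for abelian $p$-groups and for generalised quaternion groups, and it
passes to direct products. Moreover, every finite $p$-group is a quotient of a group which
satisfies it. This gives

\begin{corollary} \label{cor:pgroups}
Every finite $p$-group acts freely and holomorphically on a projective manifold with
holonomy $\SU(n)$, for infinitely many $n$.
\end{corollary}

\subsubsection{Complete intersections}
By a \emph{Calabi--Yau complete intersection} we mean a smooth complete intersection in a
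projective space which has dimension at least three and trivial canonical bundle. Within
this class Theorem \ref{thm:pgroups} is close to optimal.

\begin{theorem} \label{thm:ci}
Let $G$ be a non-trivial finite group.
\begin{enumerate}
\item If $G$ acts freely and holomorphically on a Calabi--Yau complete intersection, then
$G$ is a $p$-group for some prime $p$, and $\{g \in G \mid g^p=1\}$ is a subgroup.
\item If $|G|$ is divisible by $2$ or by $3$, then $G$ has such an action if and only if it
is a $p$-group whose elements of order $p$ commute.
\end{enumerate}
\end{theorem}

We do not know whether every finite group is the fundamental group of a manifold with
holonomy $\SU(n)$. By Theorem \ref{thm:ci}, complete intersections in projective space
cannot achieve this.

\subsection{Notes}
The structure of a closed Ricci-flat manifold, up to finite coverings, is described in
\cite{CG} and \cite{FW}, and in the K\"ahler case in \cite{Beauville}. For torsion-free
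groups Theorem \ref{thm:ricciflat} follows from Bieberbach's theory of flat manifolds.
Flat projective manifolds were studied by Johnson \cite{Johnson}.

The passage from finite to infinite groups by twisted products is not new. Wilking
\cite{Wilking} uses it for nonnegative and almost nonnegative curvature. Baues and
Riesterer \cite{BR} use it with a complex torus and Serre's varieties, and we also need
their result on invariant polarisations (Lemma \ref{lem:polarisation}). What has to be
supplied here is a Ricci-flat factor with a free action and a prescribed action on the
volume form. Very recently, Guo, Kusakabe and Wang \cite{GKW} realised the virtually
abelian K\"ahler groups by compact K\"ahler Oka manifolds. These are special in the sense
of Campana, but the Oka property does not force the first Chern class to vanish.

Theorem \ref{thm:pgroups} extends Godeaux's action of $\bbZ/5$ on the Fermat quintic and
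Beauville's action of the quaternion group on an intersection of four quadrics
\cite{BeauvilleQ}. Further non-abelian fundamental groups of Calabi--Yau threefolds were
found by Borisov and Hua \cite{BH}. Hua \cite{Hua} classified the free actions on
intersections of four quadrics in $\bbP^7$, and Braun \cite{Braun} treated complete
intersection threefolds in products of projective spaces. The holomorphic Lefschetz formula
is a standard tool in such classifications, and we use it for Theorem \ref{thm:ci}.

The coinduction in Lemma \ref{lem:coinduction} is a classical device from transformation
groups. It is familiar from the proof that finite groups act freely on products of spheres,
compare \cite{Oliver}. The argument of Lemma \ref{lem:minors} is known from work on
Snevily's conjecture, compare \cite{Arsovski}.

\subsection{Structure of the paper}
Section 2 contains the construction of complete intersections, and the proofs of Theorem
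\ref{thm:pgroups} and Corollary \ref{cor:pgroups}. In section 3 we pass from groups of prime
order to all finite groups and obtain Theorem \ref{thm:finite}, see Proposition
\ref{prop:main}. Theorems \ref{thm:ricciflat}, \ref{thm:almost} and \ref{thm:kaehler} are
proved in section 4, and Theorem \ref{thm:ci} in section 5.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Free actions of $p$-groups}
In this section we write down explicit equations for the varieties of Theorem
\ref{thm:pgroups}.

\paragraph{Conventions and standard facts}
We let $\mu_e \subset \bbC^*$ denote the group of $e$-th roots of unity. Let
$X \subset \bbP^{r-1}$ be a smooth complete intersection of dimension $n \geq 3$, defined by
forms of degrees $d_1,\dots,d_m \geq 2$. We use the following facts.
\begin{itemize}
\item $X$ is simply connected, and its Picard group is generated by $\cO_X(1)$.
\item $X$ is projectively normal, and $H^i(X,\cO_X(l))=0$ for $0<i<n$ and all $l$.
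\item $K_X = \cO_X(\sum d_j - r)$.
\end{itemize}
By \cite{Yau}, a compact K\"ahler manifold with trivial canonical bundle has a Ricci-flat
K\"ahler metric. If $\sum d_j = r$, then $X$ is simply connected and has no non-zero
holomorphic forms of degree $0<i<n$. Any such metric on $X$ therefore has holonomy $\SU(n)$,
see \cite{Beauville}. Recall also that the quotient of a smooth projective variety by a free
holomorphic action of a finite group is smooth and projective.

\subsection{Invariant matrices}
We need systems of linear equations which are symmetric and, at the same time, in general
position.

\begin{lemma} \label{lem:minors}
Let a finite group $Q$ act freely on two finite sets $I$ and $J$. There is a complex matrix
$A=(a_{ij})_{i \in I, j \in J}$ such that $a_{qi,qj}=a_{ij}$ for all $q \in Q$, and such
that all square submatrices of $A$ are invertible.
\end{lemma}
\begin{proof}
Choose an indeterminate for each orbit of $Q$ on $I \times J$, and place it in all positions
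of that orbit. Since both actions are free, an indeterminate occurs at most once in each row
and at most once in each column.

We claim that every minor of this matrix is a non-zero polynomial, and argue by induction on
its size. The empty minor is $1$. Given a non-empty square submatrix, pick an indeterminate
$t$ which occurs in it, say exactly $s$ times. These $s$ entries lie in distinct rows and
distinct columns. Hence the coefficient of $t^s$ in the determinant is, up to sign, the minor
obtained by deleting these rows and columns. It is non-zero by induction.

Now substitute complex numbers at which none of the finitely many minors vanishes.
\end{proof}

\subsection{Intersections of diagonal hypersurfaces}
Let $P$, $k$ and $m$ be as in Theorem \ref{thm:pgroups}. By hypothesis,
$$ N = \{ g \in P \mid g^p = 1\} $$
is a non-trivial elementary abelian normal subgroup. Put $Q=P/N$, write $\bar g$ for the
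image of $g$ in $Q$, and choose a section of sets $s: Q \to P$. Define
$$ J = \Hom(N,\mu_p) \times \{1,\dots,k\} \times Q \; . $$
This set has $k|P|=pm$ elements, and $Q$ acts freely on it by left multiplication in the last
factor. Let $V=\bbC^J$, with basis $e_j$ and coordinates $x_j$. We let $P$ act on $V$ by
\begin{equation} \label{eq:action}
 g \cdot e_{(\chi,l,q)} = \chi\big( s(\bar g q)^{-1} g\, s(q) \big)\, e_{(\chi,l,\bar g q)} \; .
\end{equation}
For fixed $\chi$ and $l$ this is the representation induced from the character $\chi$ of $N$.
The coefficients in \eqref{eq:action} lie in $\mu_p$. Therefore
\begin{equation} \label{eq:powers}
 (gx)_{\bar g j}^{\,p} = x_j^{\,p} \qquad \text{for all } x \in V,\ g \in P,\ j \in J .
\end{equation}

Since $|Q|$ divides $|P|/p$, there is a set $I$ of $m$ elements with a free action of $Q$.
Take a matrix $A$ as in Lemma \ref{lem:minors}, and put
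$$ f_i = \sum_{j \in J} a_{ij}\, x_j^{\,p} \; , \qquad
   X = \{ f_i = 0 \text{ for all } i \in I \} \subset \bbP(V) = \bbP^{pm-1} \; . $$

\begin{proposition} \label{prop:ci}
$X$ is a Calabi--Yau complete intersection of dimension $n=(p-1)m-1$. It is preserved by $P$,
and $P$ acts freely on it.
\end{proposition}
\begin{proof}
Let $[x] \in X$. The vector $(x_j^p)_j$ is a non-zero element of the kernel of $A$, and any
$m$ columns of $A$ are linearly independent. Consequently,
\begin{equation} \label{eq:support}
 x \text{ has at least $m+1$ non-zero coordinates.}
\end{equation}
The $j$-th column of the Jacobian matrix of the $f_i$ is $p\,x_j^{p-1}$ times the $j$-th
column of $A$. By \eqref{eq:support} the Jacobian matrix has rank $m$ at $x$. So $X$ is a
smooth complete intersection of dimension $pm-1-m$. This is at least $3$, since $m \geq 4$.
The degrees add up to $pm$, so $K_X$ is trivial.

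By \eqref{eq:powers} and the invariance of $A$, we have $f_{\bar g i}(gx)=f_i(x)$. Thus $P$
preserves $X$.

Every non-trivial element of $P$ has a power of order $p$. It is therefore enough to show that
an element $g \in N$, $g \neq 1$, has no fixed point on $X$. By \eqref{eq:action}, $g$ acts
diagonally, and its eigenvalue on $e_{(\chi,l,q)}$ is $\chi(s(q)^{-1} g s(q))$. For fixed $l$
and $q$, the element $s(q)^{-1} g s(q)$ of $N$ is non-trivial. So the eigenvalue takes each
value in $\mu_p$ for exactly $|N|/p$ characters $\chi$. Hence each eigenspace of $g$ is a
coordinate subspace of dimension $k|Q||N|/p=m$. By \eqref{eq:support}, no point of $X$ lies in
an eigenspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pgroups}]
Since $X$ is simply connected, $X/P$ is a projective manifold with fundamental group $P$. As
$m$ is even, $n$ is odd. Thus $\chi(\cO_X)=0$, and then also
$\chi(\cO_{X/P})=\chi(\cO_X)/|P|=0$. The groups $H^i(X/P,\cO)=H^i(X,\cO)^P$ vanish for
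$0<i<n$. It follows that $H^n(X/P,\cO) \neq 0$, so $X/P$ has a non-zero holomorphic $n$-form.
Its pull-back to $X$ vanishes nowhere. Hence $K_{X/P}$ is trivial.

Choose a Ricci-flat K\"ahler metric on $X/P$. The holomorphic volume form is parallel, so the
holonomy group is contained in $\SU(n)$. It contains the holonomy group of the lifted metric
on $X$, which is $\SU(n)$.
\end{proof}

\subsection{Arbitrary $p$-groups as quotients}

\begin{lemma} \label{lem:cover}
Every non-trivial finite $p$-group $P$ is a quotient $\tilde P/E$ of a finite $p$-group
$\tilde P$, where $E$ is elementary abelian and contains all elements of order $p$.
\end{lemma}
\begin{proof}
Let $C \leq P$ be a subgroup of order $p$, and identify it with $\bbZ/p$. Left multiplication
on $P$ commutes with the free right action of $C$. After a choice of coset representatives,
this embeds $P$ in the wreath product
$$ (\bbZ/p)^{P/C} \rtimes \Sym(P/C) \; . $$
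An element $c \neq 1$ of $C$ fixes the coset $C$, and its component at this coset is non-zero.
Let $P_C$ be the preimage of $P$ in $(\bbZ/p^2)^{P/C} \rtimes \Sym(P/C)$. It is an extension of
$P$ by an elementary abelian $p$-group. Any lift of $c$ to $P_C$ fixes the coset $C$, and its
component there generates $\bbZ/p^2$. So the order of the lift is divisible by $p^2$.

Let $\tilde P$ be the fibre product over $P$ of all the groups $P_C$, and let $E$ be the kernel
of $\tilde P \to P$. It is elementary abelian. If an element of order $p$ did not lie in $E$,
its image in $P$ would generate some $C$, and its image in $P_C$ would be a lift of order $p$.
We have just excluded this.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pgroups}]
We may assume that $P$ is non-trivial. Apply Theorem \ref{thm:pgroups} to $\tilde P$, which then
acts freely on $X$. The manifold $X/E$ lies between $X$ and $X/\tilde P$, so it has holonomy
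$\SU(n)$. The group $P=\tilde P/E$ acts freely on it. Varying $k$ gives infinitely many $n$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Free actions of arbitrary finite groups}
Let $\mathcal C$ denote the class of simply connected smooth projective varieties with trivial
canonical bundle. It is closed under products. Let a finite group $G$ act holomorphically on
$Y \in \mathcal C$, and let $\sigma$ be a holomorphic volume form on $Y$. Then
$g^*\sigma = \chi_Y(g)\,\sigma$ for a homomorphism $\chi_Y: G \to \bbC^*$, which we call the
\emph{volume character}. For the diagonal action on a product we have
$\chi_{Y \times Y'} = \chi_Y \chi_{Y'}$.

This section is devoted to the following result.

\begin{proposition} \label{prop:main}
Let $G$ be a finite group and $\chi: G \to \bbC^*$ a homomorphism. Then $G$ acts freely and
holomorphically on some $Y \in \mathcal C$, with volume character $\chi$.
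\end{proposition}

We deal with the fixed points and with the character separately.

\begin{lemma} \label{lem:coinduction}
Let $C \leq G$ be a subgroup which acts freely and holomorphically on $X \in \mathcal C$. Then
$G$ acts holomorphically on $X^{[G:C]}$ in such a way that $C$ acts freely.
\end{lemma}
\begin{proof}
Consider the set
$$ Z = \{ \varphi: G \to X \mid \varphi(cg) = c\,\varphi(g) \text{ for all } c \in C,\ g \in G \} \; , $$
with the action $(h\varphi)(g) = \varphi(gh)$ of $h \in G$. Evaluation at representatives $g_i$
of the cosets $Cg$ identifies $Z$ with $X^{[G:C]}$. If $g_i h = c g_j$ with $c \in C$, then
$(h\varphi)(g_i) = c\,\varphi(g_j)$. So $h$ permutes the factors and acts on them by elements of
$C$. In particular, it is holomorphic. Finally, if $c \in C$ fixes $\varphi$, then
$$ \varphi(1) = (c\varphi)(1) = \varphi(c) = c\,\varphi(1) \; , $$
and therefore $c=1$.
\end{proof}

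\begin{lemma} \label{lem:character}
Every homomorphism $\psi: G \to \bbC^*$ is the volume character of an action of $G$ on some
$F \in \mathcal C$.
\end{lemma}
\begin{proof}
Let $e \geq 5$ be a multiple of $|G|$, and let $F \subset \bbP^{e-1}$ be the hypersurface defined
by $f = x_1^e + \dots + x_e^e$. Let $g \in G$ multiply $x_1$ by $\psi(g)$ and fix the other
coordinates. This preserves $f$. A volume form on $F$ is the residue of
$$ \frac1f \sum_i (-1)^i x_i \, dx_1 \wedge \dots \wedge \widehat{dx_i} \wedge \dots \wedge dx_e \; , $$
and $g^*$ multiplies this form by $\psi(g)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $C \leq G$ be a subgroup of prime order. By Proposition \ref{prop:ci}, $C$ acts freely on a
member of $\mathcal C$. By Lemma \ref{lem:coinduction}, $G$ then acts on some
$Z_C \in \mathcal C$ so that $C$ acts freely. Let
$$ Z = \prod_C Z_C $$
be the product over all subgroups of prime order, with the diagonal action of $G$. A non-trivial
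stabiliser of a point of $Z$ would contain some $C$, and this $C$ would fix a point of $Z_C$.
Hence $G$ acts freely on $Z$.

Now choose $F$ as in Lemma \ref{lem:character} for $\psi = \chi\, \chi_Z^{-1}$, and put
$Y = Z \times F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Take $\chi=1$ in Proposition \ref{prop:main}. The volume form descends to the smooth projective
variety $Y/G$, and $\pi_1(Y/G)=G$.
\end{proof}

Lifting a Ricci-flat K\"ahler metric from $Y/G$ to $Y$, we also obtain

\begin{corollary} \label{cor:isometric}
Every finite group acts freely and isometrically on a simply connected closed Ricci-flat manifold.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of manifolds with infinite fundamental group}
We now combine Proposition \ref{prop:main} with tori and nilmanifolds, following the method of
\cite{Wilking} and \cite{BR}.

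\subsection{Twisted products}
Let $\Gamma$ be finitely generated and virtually nilpotent. It has a normal subgroup $\Lambda$ of
finite index which is nilpotent and torsion-free. If $\Gamma$ is virtually abelian we take
$\Lambda = \bbZ^d$, as in \eqref{eq:ext}. Put $G=\Gamma/\Lambda$. By Mal'cev's theorems
\cite[Chapter II]{Raghunathan}, $\Lambda$ is a cocompact lattice in a simply connected nilpotent
Lie group $L$, and each automorphism of $\Lambda$ extends uniquely to $L$.

\begin{lemma} \label{lem:affine}
There are an action of $G$ on $L$ by Lie group automorphisms and a homomorphism
$\Gamma \to L \rtimes G$, which restricts to the inclusion $\Lambda \subset L$ and induces the
identity on $G$. If $\Lambda=\bbZ^d$, then $G$ acts on $L=\bbR^d$ through $\mu$.
\end{lemma}
\begin{proof}
The conjugation action of $\Gamma$ on $\Lambda$ extends to $L$. The elements
$(\lambda^{-1},\lambda)$, $\lambda \in \Lambda$, form a normal subgroup of $L \rtimes \Gamma$. The
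quotient by it is an extension of $G$ by $L$ which contains $\Gamma$. It remains to see that any
extension of $G$ by a simply connected nilpotent Lie group $L$ splits.

We use induction on $\dim L$. The centre $W$ of $L$ is a real vector space. By induction, the
extension of $G$ by $L/W$ splits. The preimage of a complement is an extension of $G$ by $W$. This
splits too, because $H^2(G,W)=0$ for a finite group and a uniquely divisible module.
\end{proof}

The group $L \rtimes G$ acts on $L$ by $(\ell,g)\,x = \ell \cdot g(x)$, and hence so does $\Gamma$.
Suppose that $G$ acts freely on a simply connected closed manifold $Y$. Let $\Gamma$ act diagonally
on $L \times Y$. The quotient by $\Lambda$ is the closed manifold $(\Lambda \backslash L) \times Y$,
and $G$ acts freely on it. Therefore
\begin{equation} \label{eq:M}
 M = \Gamma \backslash (L \times Y) = G \backslash \big( (\Lambda \backslash L) \times Y \big)
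\end{equation}
is a closed manifold with $\pi_1(M)=\Gamma$.

\subsection{Riemannian metrics}
Choose $Y$ as in Corollary \ref{cor:isometric}. Every $G$-invariant inner product on the Lie algebra
$\mathfrak l$ of $L$ defines a left invariant metric on $L$ which is preserved by $\Gamma$. Its
product with the metric of $Y$ descends to $M$.

\begin{proof}[Proof of Theorem \ref{thm:ricciflat}]
The condition is necessary by the theorem of Cheeger and Gromoll. Conversely, if $\Gamma$ is finitely
generated and virtually abelian, then $L=\bbR^d$ is flat, and so $M$ is Ricci-flat.

To raise the dimension, multiply $M$ by a simply connected closed Ricci-flat manifold. Smooth
hypersurfaces of degree $e \geq 4$ in $\bbP^{e-1}$ provide these in all even real dimensions from $4$
on. Their products with a simply connected closed $7$-manifold of holonomy $G_2$ \cite{Joyce} provide
them in all odd dimensions from $11$ on.
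\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:almost}]
In each dimension there is an $\epsilon>0$ such that a closed manifold with diameter at most one and
$\Ric \geq -\epsilon$ has virtually nilpotent fundamental group, see \cite{KW}. So the condition is
necessary.

Conversely, consider the manifold \eqref{eq:M}. Let
$\mathfrak l = \mathfrak l^1 \supset \mathfrak l^2 \supset \cdots$ be the lower central series. Fix a
$G$-invariant inner product on $\mathfrak l$, and let $\mathfrak v_i$ be the orthogonal complement of
$\mathfrak l^{i+1}$ in $\mathfrak l^i$. These subspaces are $G$-invariant. For $0<t \leq 1$, multiply
all lengths in $\mathfrak v_i$ by $t^{3^i}$. This gives $G$-invariant inner products on $\mathfrak l$,
and hence metrics $g_t$ on $M$.

The bracket $[\mathfrak v_i,\mathfrak v_j]$ has a component in $\mathfrak v_l$ only if
$l > \max(i,j)$. With respect to rescaled orthonormal bases of the $\mathfrak v_i$, the corresponding
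structure constants are multiplied by $t^{3^l-3^i-3^j}$, and the exponent is positive. So all structure
constants tend to zero with $t$. The curvature of a left invariant metric is a homogeneous quadratic
expression in them, so the curvature of $L$ tends to zero as well. The metric on $Y$ is fixed and
Ricci-flat. Thus the Ricci curvature of $g_t$ tends to zero uniformly, while its sectional curvature
stays bounded. Since $g_t \leq g_1$, the diameters are bounded, and a fixed rescaling makes them at
most one.
\end{proof}

\begin{remark}
The dimension has to depend on the group. By \cite{KW}, the fundamental group of a closed Ricci-flat
manifold has a nilpotent subgroup whose index is bounded in terms of the dimension.
\end{remark}

\subsection{Projective varieties}
The next lemma is due to Johnson \cite{Johnson} and to Baues and Riesterer \cite[Theorem 1.9]{BR}. We
include a short form of the argument in \cite{BR}.

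\begin{lemma} \label{lem:polarisation}
Let $\mu: G \to \GL(d,\bbZ)$ be a representation of a finite group, and assume that $\mu(G)$ commutes
with a complex structure on $\bbR^d$. Then it commutes with a complex structure $J$ for which
$(\bbR^d,J)/\bbZ^d$ is an abelian variety.
\end{lemma}
\begin{proof}
The imaginary part of an invariant Hermitian inner product for the given complex structure is a
non-degenerate invariant alternating form. The invariant alternating forms constitute a vector space
defined over $\bbQ$, and non-degeneracy is an open condition. Hence there is a non-degenerate invariant
alternating form $\omega$ which is rational. After scaling, it is integral on $\bbZ^d$.

Choose an invariant inner product and write $\omega(u,v) = \langle Bu,v \rangle$. Then $B$ is skew,
invertible, and commutes with $\mu(G)$. Let $S$ be the positive definite square root of $-B^2$, and put
$J=BS^{-1}$. This map is orthogonal, it commutes with $B$ and with $\mu(G)$, and $J^2=-\id$. Therefore
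$\omega(Ju,Jv)=\omega(u,v)$, and $\omega(u,Ju)=\langle Su,u \rangle>0$ for $u \neq 0$. These are the
Riemann conditions for a polarisation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kaehler}]
Condition 1 implies 2 by Yau's theorem. Condition 2 implies 3, since the first Chern form of a
Ricci-flat K\"ahler metric vanishes. A compact K\"ahler manifold with nef anticanonical bundle has
virtually abelian fundamental group by the work of P\u{a}un \cite{Paun1,Paun2}, so 3 implies 4. The
implication from 4 to 5 is \cite[Theorem 1.1]{BR}.

Assume 5, and choose $J$ as in Lemma \ref{lem:polarisation}. By Lemma \ref{lem:affine}, $\Gamma$ acts
on $(\bbR^d,J)$ by affine maps whose linear parts lie in $\mu(G)$. So $G$ acts holomorphically on the
abelian variety $T=(\bbR^d,J)/\bbZ^d$. It multiplies the translation invariant volume form of $T$ by
the character
$$ \delta(g) = {\det}_{\bbC}\, \mu(g) \; . $$
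By Proposition \ref{prop:main}, $G$ acts freely on some $Y \in \mathcal C$ with volume character
$\delta^{-1}$. Then $G$ acts freely on the projective manifold $T \times Y$ and preserves its volume
form. The quotient is a smooth projective variety with trivial canonical bundle. It is the manifold
\eqref{eq:M}, so its fundamental group is $\Gamma$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Groups acting freely on complete intersections}
It remains to prove Theorem \ref{thm:ci}. Let $G$ be a non-trivial finite group which acts freely on a
Calabi--Yau complete intersection $X \subset \bbP(V)$. We may assume that the degrees
$d_1,\dots,d_m$ of its equations are at least two.

\subsection{A determinantal identity}
Let $S$ be the ring of polynomial functions on $V$, let $S_+$ be its irrelevant ideal, and let
$\mathfrak a \subset S$ be the ideal of $X$. Every automorphism of $X$ preserves $\cO_X(1)$, and
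$H^0(X,\cO_X(1))=S_1$. So $G$ acts by projective linear maps. Let $\tilde G \leq \GL(V)$ be its
preimage. This group is generated by the scalars and the finite group $\tilde G \cap \SL(V)$. Hence
its elements are semisimple, and $S_+\mathfrak a$ has a $\tilde G$-stable graded complement $U$ in
$\mathfrak a$. A homogeneous basis of $U$ is a regular sequence with degrees $d_1,\dots,d_m$.

\begin{lemma} \label{lem:identity}
Let $h \in \tilde G$ be a non-scalar element. Choose a homogeneous basis of $U$ consisting of
eigenvectors of $h$, and let $u_j$ be the eigenvalue on the basis vector of degree $d_j$. Then
\begin{equation} \label{eq:identity}
 \det\big(1 - t\,h \mid S_1\big) = \prod_{j=1}^m \big(1-u_j t^{d_j}\big) \; .
\end{equation}
\end{lemma}
\begin{proof}
The Koszul complex $\bigwedge^\bullet U \otimes S$ is an equivariant graded resolution of
$R=S/\mathfrak a$. Taking traces gives
$$ \sum_{l \geq 0} \tr(h \mid R_l)\, t^l = \frac{\prod_j (1-u_j t^{d_j})}{\det(1-t\,h \mid S_1)} \; . $$
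For $l>0$ we have $R_l = H^0(X,\cO_X(l))$, and the higher cohomology of $\cO_X(l)$ vanishes because
$K_X$ is trivial. Since $h$ has no fixed point on $X$, the holomorphic Lefschetz formula \cite{AB}
shows that $\tr(h \mid R_l)=0$. So the left hand side equals $1$.
\end{proof}

\begin{proposition} \label{prop:necessary}
There is a prime $p$ such that all $d_j$ equal $p$, and $G$ is a $p$-group. An element $g \in G$
satisfies $g^p=1$ if and only if its lifts to $\tilde G$ act on $U$ by scalars. In particular, these
elements form a subgroup $N$.
\end{proposition}
\begin{proof}
Let $g \in G$ have prime order $p$, and let $h$ be a lift. Then $h^p$ acts on $S_1$ as a scalar $c$, so
all eigenvalues of $h$ on $S_1$ are $p$-th roots of $c$. By \eqref{eq:identity}, all $d_j$-th roots of
$u_j$ are among these eigenvalues. Hence $\mu_{d_j} \subset \mu_p$. This forces $d_j=p$, and then
$u_j=c$, for every $j$. Thus $p$ is the only prime dividing $|G|$, and $h$ acts on $U$ as a scalar.

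Conversely, let a non-scalar element $h \in \tilde G$ act on $U$ as the scalar $u$. By
\eqref{eq:identity}, every eigenvalue of $h$ on $S_1$ is a $p$-th root of $u$. Since $h$ is semisimple,
\begin{equation} \label{eq:hp}
 h^p = u \cdot \id \quad \text{on } S_1 \; .
\end{equation}
So the image $g$ of $h$ in $G$ satisfies $g^p=1$.
\end{proof}

\subsection{The primes two and three}

\begin{proposition} \label{prop:small}
If $p \leq 3$, then $N$ is abelian.
\end{proposition}
\begin{proof}
A group of exponent two is abelian, so let $p=3$. Let $H \leq \tilde G$ be the subgroup which acts
trivially on $U$. A lift of an element of $N$ can be rescaled to lie in $H$, so $H$ maps onto $N$. Every
$h \in H$ satisfies $h^3=1$. This follows from \eqref{eq:hp} if $h$ is not a scalar, and it is clear for
scalars since $U$ consists of cubics.

Suppose that the images of $a,b \in H$ in $N$ do not commute. A group of exponent three with two
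generators has order at most $27$ \cite[\S 18.2]{Hall}. So $K=\langle a,b \rangle$ is the Heisenberg group
of order $27$. Its centre is generated by $z=[a,b]$, and the image of $z$ in $G$ is non-trivial.

Choose an eigenspace of $z$ on $V$ with eigenvalue different from $1$. It is $K$-stable, and therefore
contains a three-dimensional irreducible representation $W$ of $K$. In suitable coordinates $y_0,y_1,y_2$
on $W$, the element $a$ acts as ${\rm diag}(1,\zeta,\zeta^2)$, with $\zeta$ a primitive cube root of unity,
and $b$ permutes the coordinates cyclically. The $K$-invariant cubics on $W$ are then spanned by
$$ y_0^3+y_1^3+y_2^3 \quad \text{and} \quad y_0y_1y_2 \; . $$
Both vanish at $(0:1:-1)$. The equations of $X$ lie in $U$ and are $K$-invariant, so this point of
$\bbP(W)$ belongs to $X$. It is fixed by $z$, which contradicts the freeness of the action.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ci}]
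The first part is contained in Proposition \ref{prop:necessary}. In the second part, the condition is
necessary by Propositions \ref{prop:necessary} and \ref{prop:small}, and it is sufficient by Proposition
\ref{prop:ci}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
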